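# Directed Subset Feedback Vertex Set in $2^{O(k)}(n+m)$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Directed Subset Feedback Vertex Set we are given a digraph with $n$ vertices and $m$ arcs in which some vertices are marked. The task is to delete at most $k$ vertices so that no cycle passes through a marked vertex. The problem is fixed-parameter tractable, and the best published running time is $k^{O(k^2)}n^{O(1)}$.

We give a deterministic algorithm that runs in $2^{O(k)}(n+m)$ time. The method also gives a single-exponential algorithm for Symmetric Directed Multiway Cut. Our main ingredient is a single-exponential bound on the number of undominated partial solutions. Its proof adapts an idea of Nederlof, Swennenhuis and Węgrzycki from makespan scheduling: instead of guessing the order of a small set of vertices, split a normalized solution recursively with the help of short descriptions.

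## 1 Introduction

Breaking cyclic dependencies by few deletions is a basic problem on digraphs, and often only some of the cycles are harmful. In Directed Subset Feedback Vertex Set (Subset-DFVS), the input is a digraph, a set of *marked* vertices and an integer $k$. We ask for at most $k$ vertices that meet every directed cycle through a marked vertex. If all vertices are marked, this is Directed Feedback Vertex Set (DFVS).

Chen et al. [2] solved DFVS in $4^k k!\,n^{O(1)}$ time. The subset version turned out to be harder. Chitnis, Cygan, Hajiaghayi and Marx [3] solved it in $2^{O(k^3)}n^{O(1)}$ time, and Chu et al. [4] recently improved this to $k^{O(k^2)}n^{O(1)}$. On undirected graphs, $4^kn^{O(1)}$ time suffices [11]. This leaves the following question.

**Open Problem 1** (cf. [3]). *Can Subset-DFVS be solved in $2^{O(k)}n^{O(1)}$ time?*

We answer it affirmatively.

**Theorem 1.1.** *Subset-DFVS can be solved deterministically in $2^{O(k)}(n+m)$ time.*

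The proof applies to a wider family of problems.

**Theorem 1.2.** *Given a digraph with marked vertices and integers $k\ge1$, $r\ge0$, one can decide in $2^{O((r+1)k)}n(n+m)$ time whether at most $k$ vertices meet every closed walk that visits more than $r$ distinct marked vertices.*

The case $r=0$ is Subset-DFVS. The case $r=1$ is Symmetric Directed Multiway Cut, where any number of marked vertices must be placed in distinct strong components. Marking all vertices gives deletion to strong components of bounded size. In each case the algorithm also finds a solution.

Iterative compression [20] provides a set $W$ of at most $k+1$ *terminals* that meets all forbidden closed walks. We start from two earlier ways of exploiting such a small set.

- Chen et al. [2] guess the order of $W$ after the deletion, and then remove the terminals from last to first using important cuts. The guess costs a factor $k!$.
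- Nederlof, Swennenhuis and Węgrzycki [17] face the same factor when they schedule unit jobs whose comparability graph has a small vertex cover. They avoid it by putting the schedule in a normal form, based on work of Dolev and Warmuth [6]. A short *fingerprint* then suffices to split the schedule into two independent subproblems.

We bring the second approach to the first setting. Our normalized partial solutions are called *critical sets*. The *weight* of such a set is the number of its terminals plus the number of deletions it needs. The main technical result, Theorem 4.1, says that for fixed $r$ and fixed sources there are only $2^{O(j)}$ critical sets of weight $j$. A dynamic program over subsets of $W$ that discards dominated entries is then fast enough.

**Our approach for Theorem 4.1.** In [17] the jobs outside the cover are pairwise incomparable, and a matching distributes them between the subproblems. Here $G-W$ is a general digraph, which need not even be acyclic. The solution of one subproblem changes the other, so the numbers of possibilities multiply. Spending $\Theta(j)$ bits on each level of the recursion would therefore be too expensive.

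We use two kinds of savings. Splitting off a small subproblem of weight $s$ saves about $s^{0.98}$ bits. Enclosing $\mu$ units of weight in a region with known exits saves about $\mu$ bits, because the region never has to be searched again. The difficulty is that small subproblems behind the exits may use up the enclosed weight. We resolve it as follows.

> **Key Insight.** Some region encloses $\Omega(\mu)$ units of weight, has $O(\mu)$ exits, and can be described gradually. Already $O(\mu(2/3)^t)$ bits determine a list of $\mu2^{O(4^t)}$ vertices that meets every path from its exits to the terminals.

We use the coarse lists to split off large subproblems and the fine lists to split off small ones. If much weight is removed at some precision, these splits pay for the description so far. Otherwise most of the enclosed weight survives, and it pays for the full description.

### Related Work

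**Parameterized algorithms.** The best published bound for DFVS is $k!\,2^{o(k)}(n+m)$ [21], and single-exponential algorithms are known on planar digraphs [15]. Lokshtanov, Ramanujan and Saurabh [14] showed how to make compression algorithms for such problems linear in the input size. Eiben, Rambaud and Wahlström [7] proved Symmetric Directed Multiway Cut fixed-parameter tractable. Deletion to strong components of size at most $r$ was studied in [10, 18], with running time $2^{O(k\log(kr))}n^{O(1)}$.

**Techniques.** Important cuts are due to Marx [16]. Anand et al. [1] use them to bound the number of terminal sets that can remain reachable after few deletions. The anti-isolation lemma of Pilipczuk and Wahlström [19] is related in spirit to our lists. Our choice of thresholds in Section 4.3 is a form of region growing [9, 13]. Unlike [3, 4], we do not use shadow removal.

**Approximation and kernels.** Even et al. [8] gave approximation algorithms for Subset-DFVS. Polynomial kernels are unlikely already for DFVS [12].

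### Organization

Section 2 fixes notation. Section 3 introduces critical sets and treats a single strong component. Section 4 proves the counting theorem, and Section 5 derives the algorithms. Section 6 lists open questions.

## 2 Preliminaries

Let $G$ be a digraph, $|G|$ its number of vertices and arcs, and $Q\subseteq V(G)$. We write $\delta_G(Q)$ for the set of arcs leaving $Q$. For an arc set $S$, let $S_Q$ be the arcs of $S$ with tail in $Q$, and let $S-Q$ be those with no end in $Q$.

For $Y\subseteq Q$, let $Q\langle Y\rangle$ be the set of vertices reachable from $Y$ in $G[Q]$. We say that $Y$ *generates* $Q$ if $Q\langle Y\rangle=Q$. Note that $\delta_G(Q\langle Y\rangle)\subseteq\delta_G(Q)$. Closed walks have at least one arc, and logarithms are binary.

We use important cuts in the following form.

**Lemma 2.1** ([5, Proposition 8.35 and Theorem 8.36]). *Let $X,Y$ be disjoint vertex sets of a digraph $H$, and let $b\ge0$. Call a set a* side *if it is generated by $X$ and disjoint from $Y$. In $2^{O(b)}|H|$ time one can list at most $4^b$ sides such that every side $Z$ with $|\delta_H(Z)|\le b$ is contained in a listed side $Z'$ with $|\delta_H(Z')|\le|\delta_H(Z)|$.*

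**Networks.** Until Section 5.2 we delete arcs rather than vertices. Fix $r\ge0$. Some arcs are *red*, and a closed walk is *bad* if it contains more than $r$ distinct red arcs. A *network* is such a digraph with a set $W$ of *terminals* such that:

- every bad closed walk visits a terminal;
- all out-degrees are at most $2$, and terminals have out-degree at most $1$.

Induced subgraphs of networks are networks, and we restrict vertex sets to them without comment. A network is *trimmed* if every vertex can reach a terminal.

**Solutions and weights.** A *solution for* $F\subseteq V(G)$ is a set $S$ of arcs with tails in $F$ such that $\delta_G(F)\subseteq S$ and $G[F]-S$ has no bad closed walk. Let $c_G(F)$ be the size of an *optimal*, that is, smallest, solution. The *weight* of $F$ is
$$\omega_G(F)=c_G(F)+|W\cap F|.$$
We omit $G$ when it is clear. If $F$ has no terminal, then $c(F)=|\delta(F)|$. In a trimmed network every nonempty set has positive weight.

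**Claim 2.2.** *If $S$ is a solution for $F$ in $G$, then $S-Q$ is a solution for $F\setminus Q$ in $G-Q$. If $T$ is a solution for $Q$ in $G$ and $S'$ is a solution for $F'$ in $G-Q$, then $T\cup S'$ is a solution for $Q\cup F'$ in $G$.*

*Proof.* The first statement follows by restriction. For the second, no arc leaves $Q$ once $T$ is deleted. So a remaining closed walk lies inside $Q$ or avoids it. ∎

## 3 Critical Sets

### 3.1 Definition and existence of critical sets

**Definition 3.1 (Tight sets).** A set $Q$ is *$S$-closed* if $\delta(Q)\subseteq S$. A set $Q\subseteq F$ is *tight in $F$* if it is $S$-closed for some optimal solution $S$ for $F$.

After removing a tight set $Q$, we always regard $F\setminus Q$ as a set in $G-Q$.

**Lemma 3.2.** *Let $S$ be optimal for $F$, and let $Q\subseteq F$ be $S$-closed.*

*(a) $S_Q$ is optimal for $Q$, and $S-Q=S\setminus S_Q$ is optimal for $F\setminus Q$. The union of any optimal solutions for these two sets is optimal for $F$. In particular, $\omega_G(F)=\omega_G(Q)+\omega_{G-Q}(F\setminus Q)$.*

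*(b) If $R$ is tight in $Q$, then $R$ is tight in $F$ and $Q\setminus R$ is tight in $F\setminus R$. If $R$ is tight in $F\setminus Q$, then $Q\cup R$ is tight in $F$.*

*(c) If $Q'\supseteq Q$ is tight in $F$, then $\omega(Q')\ge\omega(Q)$.*

*Proof.* The sets $S_Q$ and $S-Q$ are disjoint solutions for the two parts. Hence $c(F)\ge c(Q)+c_{G-Q}(F\setminus Q)$, and Claim 2.2 gives the reverse inequality. This proves (a), and (b) follows by combining optimal solutions. For (c), Claim 2.2 gives $c_{G-Q'}(F\setminus Q')\le c_{G-Q}(F\setminus Q)$. Now apply (a) to both sets. ∎

Thus, for a fixed optimal $S$, the weight of every $S$-closed set $Q$ equals $|S_Q|+|W\cap Q|$. This is a sum over the vertices of $Q$, a fact that we use repeatedly.

**Definition 3.3 (Saturated and critical sets).** A set $F$ is *saturated* if every proper superset $F'$ with the same terminals has $c(F')>c(F)$. A saturated set $F\supseteq X$ is *$X$-critical* if every tight subset of $F$ that contains $X$ has weight $\omega(F)$.

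A *saturation* $\bar Q$ of $Q$ is an inclusion-maximal superset with the same terminals and $c(\bar Q)\le c(Q)$. It is saturated, but need not be unique.

If $F$ is $X$-critical, the tight set $F\langle X\rangle$ has full weight. It therefore contains all terminals of $F$ and all tails of arcs in $\delta(F)$.

**Lemma 3.4.** *Let $F$ be saturated and let $S$ be optimal for $F$.*

*(a) Suppose that $W\cap Q\subseteq F$ and that $T$ is a solution for $Q$ with $|T|+|S-Q|\le|S|$. Then $Q\subseteq F$, the set $T\cup(S-Q)$ is optimal for $F$, and $Q$ is tight in $F$.*

*(b) If $Q\subseteq F$ is $S$-closed, then each saturation $\bar Q$ is tight in $F$, has weight $\omega(Q)$, and satisfies $S-\bar Q=S-Q$.*

*(c) If $Q$ is tight in $F$, then $F\setminus Q$ is saturated. If moreover $F$ is $X$-critical, then $F\setminus Q$ is $(X\setminus Q)$-critical.*

*(d) For every $X\subseteq F$, some tight subset of $F$ is $X$-critical.*

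*(e) $G-F$ is trimmed.*

*Proof.* (a) By Claim 2.2, $T\cup(S-Q)$ is a solution for $F\cup Q$ of size at most $c(F)$. Since $F$ is saturated, $F\cup Q=F$.

(b) Let $T$ be optimal for $\bar Q$. Then $|T|\le|S_Q|$ and $S-\bar Q\subseteq S\setminus S_Q$. Part (a) applies and forces equality in both.

(c) A superset that violates saturation of $F\setminus Q$ gives, together with $Q$, one that violates saturation of $F$. Criticality follows from Lemma 3.2(a,b).

(d) Take a tight subset of minimum weight that contains $X$ and saturate it. Then use (b) and Lemma 3.2(b).

(e) The vertices that reach no terminal in $G-F$ can be added to $F$ at no cost. ∎

### 3.2 Removing one strong component

The next lemma handles terminals that end up in a common strong component.

**Lemma 3.5.** *Given a network $G$, a set $B\subseteq W$ and $b\ge1$, one can list in $2^{O((r+1)b)}|G|$ time $2^{O((r+1)b)}$ pairs $(Q,T)$, where $T$ is a solution for $Q$ and $W\cap Q=B$, with the following property.*

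*Let $|S|\le b$. Suppose that in $G-S$ the set $B$ reaches no terminal outside $B$, and that at most $r$ red arcs lie on walks from $B$ to $B$. Then some listed pair satisfies*
$$|T|+|S-Q|\le|S|.\tag{1}$$

*Proof.* We give a procedure that finds such a pair if it guesses $O((r+1)b)$ bits correctly. The list consists of its valid outputs over all guesses.

Let $R$ be the set reachable from $B$ in $G-S$ without using red arcs. Call a red arc *open* if its tail is in $R$ and it is not in $S$. The procedure will find open arcs one at a time. If the head of such an arc reaches a terminal in $G-S$, the arc lies on a walk from $B$ to $B$. We guess this, remove the colour of the arc and start over. This happens at most $r$ times, so it suffices to use $O(b)$ bits between restarts.

*Absorbing a vertex.* We maintain a terminal-free set $Q$ with a solution $T$ satisfying (1). Initially both are empty. We keep $G-Q$ trimmed by adding to $Q$ all vertices that reach no terminal in $G-Q$.

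Suppose that $v\notin Q$ reaches no terminal in $G-S$. Let $Z$ be the set reachable from $v$ in $G-Q-S$, and let $b'=|\delta_{G-Q}(Z)|\ge1$. To *absorb* $v$, guess $b'$ and a terminal-free side $Z'\supseteq Z$ from Lemma 2.1. Add $\delta_{G-Q}(Z')$ to $T$ and $Z'$ to $Q$. Then $|T|$ grows by at most $b'$ and $|S-Q|$ drops by at least $b'$. So (1) is preserved, there are at most $b$ absorptions, and together they use $O(b)$ bits.

*Finding open arcs.* We also maintain a vertex set $A$, a set $N$ of red arcs that are not open, and an arc set $J$. Initially $A=B$ and $N=J=\emptyset$. Form $H$ from $G-J$ as follows: delete the red arcs outside $N$ whose head is in $Q$, and redirect all other red arcs to a new vertex $z$.

Let $\lambda$ be the maximum number of arc-disjoint $A$–$z$ paths in $H$. Let $\lambda_N$ be this maximum when all last arcs must lie in $N$. We keep two invariants:

- some $R^*\subseteq V(G)$ contains $A\cup R$, and at most $b-|J|$ arcs of $\delta_H(R^*)$ are not open;
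- $J$ contains no open arc and no non-red arc with head in $R$.

Initially $R^*=R$ works. While $\lambda>0$, we perform one of two steps.

1. Suppose $\lambda_N<\lambda$. An augmenting path gives a red arc $e\notin N$ whose addition to $N$ increases $\lambda_N$. Guess whether $e$ is open. If it is not, add it to $N$. If it is, absorb its head or restart.
2. Suppose $\lambda_N=\lambda$. Let $A^+$ be the largest source side of a minimum $A$–$z$ cut. At least $\lambda_N=|\delta_H(A^+)|$ non-open arcs leave $R^*\cap A^+$. By submodularity of cuts, we may replace $R^*$ by $R^*\cup A^+$ and $A$ by $A^+$. Pick $f\in\delta_H(A)$. It lies on a path that ends with an arc of $N$, so it is not open. Guess whether $f$ leaves $R^*$. If so, add it to $J$. Otherwise add its head to $A$, which increases $\lambda$.

The quantity $2|J|+\lambda_N$ never decreases, and by the first invariant it is at most $2b$. It increases whenever $N$ or $J$ grows. After a head is added to $A$, either $\lambda_N$ has increased or step 1 follows. Hence there are $O(b)$ steps, and each needs $O(b)$ flow augmentations.

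*Finishing.* When $\lambda=0$, the second invariant shows that every open arc has its head in $Q$. Let $Z$ be the set reachable from $B$ in $G-Q-S$. Every red arc of $G-Q$ with tail in $Z$ now belongs to $S$.

Redirect the red arcs of $G-Q$ to $z$. Using Lemma 2.1, guess a side $Z'\supseteq Z$ that avoids $z$ and $W\setminus B$. Add $Z'$ to $Q$ and the arcs leaving it to $T$. This preserves (1). The only red arcs that survive inside $Z'$ are the at most $r$ arcs whose colour was removed. So $T$ is a solution for $Q$. ∎

### 3.3 Blocks and pieces

Different optimal solutions for $F$ may order the terminals in different ways. The following notions take all of them into account.

**Definition 3.6.** A *block* of $F$ is a tight subset of weight less than $\omega(F)$ that is generated by one terminal. A set $R$ generated by a vertex $y$ is a *piece at $y$* if there are a block $K\supseteq R$ and an optimal solution $S$ for $F$ such that both $R$ and $K$ are $S$-closed.

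In particular, if $y$ lies in a block $K$, then $K\langle y\rangle$ is a piece at $y$.

**Lemma 3.7.** *Let $F$ be saturated.*

*(a) Let $Q$ be tight in $F$. Each block of $F\setminus Q$ lies in a block of $F$ of at least the same weight. Each piece $R$ at $y$ of $F\setminus Q$ lies in a piece $R'$ at $y$ of $F$ such that*
$$\omega(F)-\omega(R')\ge\omega_{G-Q}(F\setminus Q)-\omega_{G-Q}(R)$$
*and $\omega(R'\langle u\rangle)\ge\omega_{G-Q}(R\langle u\rangle)$ for all $u\in R$.*

*(b) Let $R$ be a piece at $y$ with saturation $\bar R$. If $Q$ is tight in $\bar R$ and $v\in Q\cap\bar R\langle y\rangle$, then $Q\langle v\rangle$ is a piece at $v$.*

*Proof.* (a) Let $K$ be the block, generated by $w$. In the second statement, let it be the block that witnesses $R$. Combine the witnessing solution with an optimal solution for $Q$. The sets $(K\cup Q)\langle w\rangle$ and $R'=(R\cup Q)\langle y\rangle$ are closed under the resulting optimal solution. All statements about weights follow by summing over vertices.

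(b) Let $S$ and $K$, generated by $w$, witness $R$. Let $T$ be optimal for $\bar R$ and such that $Q$ is $T$-closed. By Lemma 3.4(b), $S'=T\cup(S\setminus S_R)$ is optimal for $F$, and $K\cup\bar R$ is $S'$-closed of weight $\omega(K)$. Hence $(K\cup\bar R)\langle w\rangle$ is an $S'$-closed block. It contains $\bar R\langle y\rangle$, and therefore the $S'$-closed set $Q\langle v\rangle$. ∎

## 4 A Single-Exponential Bound on the Number of Critical Sets

This section proves the following theorem. Nothing in it has to be computed.

**Theorem 4.1.** *For every network $G$ and every $X\subseteq V(G)$, there are $2^{O((r+1)j)}$ $X$-critical sets of weight $j$.*

### 4.1 Profiles

For the induction we record a region $P$ that has already been searched, and a bound $M$ on the weights of blocks.

**Definition 4.2 (Profile).** A *profile* is a tuple $(G,X,P,M,j)$, where $G$ is a trimmed network, $X,P\subseteq V(G)$, and $M\ge1$ and $j\ge0$ are integers. A set $F$ *fits* the profile if it is $X$-critical, has weight $j$, and satisfies:

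- **(F1)** every block of $F$ has weight at most $M$;
- **(F2)** no block of $F$ meets $X$;
- **(F3)** all terminals in $F\cap P$, and all heads of arcs from $F\langle X\rangle\cap P$ to $F\setminus P$, belong to $X$.

**Lemma 4.3.** *Let $F$ fit $(G,X,P,M,j)$.*

*(a) If $Q$ is saturated and tight in $F$, then $F\setminus Q$ fits the* residual profile *$(G-Q,X\setminus Q,P\setminus Q,M,j-\omega(Q))$.*

*(b) Every piece $R$ has weight at most $M$. The set $R\cap P$ contains no terminal and has no arc to $F\setminus P$.*

*Proof.* Part (a) follows from Lemmas 3.4(c,e) and 3.7(a), as (F3) passes to the smaller set. For (b), the piece lies in a block. Every block is contained in $F\langle X\rangle\setminus X$, so (F1) and (F3) apply. ∎

Let
$$\pi_P(F)=|W\cap F\cap P|+|\{e\in\delta_G(F):\text{the tail of }e\text{ is in }P\}|.$$
Note that $\pi_P(F)\le\omega(F)$. We will choose a large absolute constant $\alpha$ and then $\beta=O(r+1)$. The *mass* of a fitting set $F$ is $2^{\alpha\pi_P(F)}$. Put
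$$\gamma=0.98,\qquad g(M)=M^{\gamma-1},\qquad \Phi(j,M)=\beta j-\alpha j^\gamma-\alpha j\,g(M).$$

**Proposition 4.4.** *The sets that fit $(G,X,P,M,j)$ have total mass at most $2^{\Phi(j,M)}$.*

*Proof of Theorem 4.1.* The vertices that reach no terminal form a tight subset of weight zero in every saturated set. So we may delete them.

For each remaining $v\in X$, add a new vertex $v'$ with the single arc $(v',v)$. Let $X'$ be the set of new vertices. If $F$ is $X$-critical, then no optimal solution for $F\cup X'$ uses a new arc. Hence $F\cup X'$ is $X'$-critical and has the same weight. No terminal reaches $X'$, so (F2) holds. Apply Proposition 4.4 with $P=\emptyset$ and $M=j+1$. ∎

We prove Proposition 4.4 by induction on $j$. For $j=0$ only the empty set can fit, so let $j\ge1$.

**The degenerate case.** Suppose that no vertex of $X\setminus P$ reaches a terminal in $G-P$, and let $F$ fit. Every terminal of $F$ is reachable from $X$ in $G[F]$. Consider such a path from its last vertex in $X$ onwards. The path meets $P$ by assumption. By (F3) it cannot leave $P$, and its final terminal is in $X$. Thus $B:=W\cap F$ equals $W\cap X$, and by (F2) there are no blocks.

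Let $S$ be optimal for $F$. The set reachable in $G-S$ from a terminal of $B$ is tight and is not a block. So it has full weight and contains $B$. Hence $B$ lies in one strong component of $G-S$, and this component has at most $r$ red arcs. By Lemmas 3.5 and 3.4(a), one of $2^{O((r+1)j)}$ fixed sets $Q\supseteq B$ is tight in $F$.

Next let $Z=(F\setminus Q)\langle X\setminus Q\rangle$, which has no terminal. Lemma 2.1, applied in $G-Q$, gives one of $4^j$ terminal-free sides $Z'\supseteq Z$. By Lemma 3.4(a) we have $Z'\subseteq F\setminus Q$, so $Z'=Z$. The rest of $F$ is saturated and has weight zero. It therefore consists exactly of the vertices that reach no terminal in $G-Q-Z$.

So at most $2^{O((r+1)j)}$ sets fit, each of mass at most $2^{\alpha j}$. Since $\Phi(j,M)\ge(\beta-2\alpha)j$, a suitable $\beta=3\alpha+O(r+1)$ settles this case.

### 4.2 The decomposition

The following lemma formalizes the Key Insight. We prove it in Section 4.3.

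**Lemma 4.5.** *Fix a non-degenerate profile and a probability distribution on the sets that fit it. There is a family of* good *sets, of probability at least $1/2$, with the following property. Each good $F$ has an integer $\mu\ge1$, a set $Z\subseteq V(G)\setminus P$, and vertex lists $\Gamma_0,\dots,\Gamma_h$, where $h=\lfloor(\log\mu)/10\rfloor$, such that:*

- **(L1)** *$\Gamma_0$ consists of the terminals in $Z$ and the heads of the arcs in $\delta_{G-P}(Z)$, and $|\Gamma_t|\le\mu\exp(64\cdot4^t)$ for all $t$;*
- **(L2)** *$\pi_Z(F)\ge\mu/2$;*
- **(L3)** *every path in $G-P$ from $\Gamma_0$ to a terminal meets every $\Gamma_t$;*
- **(L4)** *in a code that depends only on the profile and the distribution, the first $O(\mu(2/3)^t)$ bits determine $\mu,\Gamma_h,\dots,\Gamma_t$, and for $t=0$ they also determine $Z$.*

Suppose that Proposition 4.4 fails for weight $j$, for some network and some $M$. Consider the finitely many profiles on this network with these values of $j$ and $M$. Choose one of maximum total mass, and write this mass as $\xi2^{\Phi(j,M)}$ with $\xi>1$. The profile is not degenerate. Apply Lemma 4.5 to the distribution proportional to mass, and fix a good set $F$.

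We remove saturated tight sets from $F$ one at a time. Let $F'$ and $G'$ denote the current set and network. By Lemma 4.3(a), $F'$ always fits the current residual profile. Weights, blocks and pieces refer to $F'$ and $G'$.

Call the vertices of $\Gamma_0$ *exits*. A piece $R$ at an exit is *light* if $\omega(F')-\omega(R)\ge\mu/8$. Put $s_t=2^{10t}$. A vertex $u\in\Gamma_t$ is *$t$-eligible* if it lies in a light piece $R$ with $\omega(R\langle u\rangle)\ge s_t$. By Lemma 3.7(a), a vertex that is not $t$-eligible never becomes $t$-eligible later.

**Phases.** We perform phases $t=h,h-1,\dots,0$. In phase $t$, while there is a $t$-eligible vertex, we take the first one in $\Gamma_t$ and perform a *round* from it. We *abort* the entire process as soon as the weight removed in phase $t$ reaches
$$q_t=\mu\,(0.9)^t/80.$$

**Rounds.** Let $u$ be the chosen vertex, and let $R$, a piece at the exit $y$, witness its eligibility. Initialize a working set $A$ as a saturation $\bar R$. For $v\in A$ write $\rho(v)=\omega(A\langle v\rangle)$.

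- A *step* at $v\in A$ chooses a $\{v\}$-critical tight subset $Q$ of $A$ and removes it from $A$, $F'$ and $G'$. The *heads* of the step are the heads of the arcs in $\delta_{G'}(Q)$. There are at most $\omega(Q)$ of them.
- A *run* from $v$ makes a step at $v$. If some head of this step lies in $A$, the run continues from such a head with maximum $\rho$. Otherwise it ends.
- The round starts with a run from $u$. While the round has removed weight less than $2^{4t}$, it starts another run from a head $v\in A$ of one of its steps with $\rho(v)\ge2^{4t}$.

By Lemmas 3.2 and 3.4, $A$ stays saturated and tight in $F'$, and every step is possible.

**Claim 4.6.** *A head for starting another run always exists. The weights $\omega_i$ removed in a completed run of phase $t$ satisfy $\sum_i\log(1+\omega_i)\ge4t$.*

*Proof.* Suppose that $\rho(v)=\rho_0$, and that subsequent steps of total weight $p$ remove $v$. Every surviving vertex of the old set $A\langle v\rangle$ is reachable in the new $A$ from one of the at most $p$ heads of these steps. Let $\rho_1$ be the largest new value of $\rho$ at such a head, or $0$ if there is none. Summing weights in a common optimal solution gives
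$$\rho_0\le p+p\rho_1.\tag{2}$$

At the start of the round, $\rho(u)\ge2^{10t}$ by Lemma 3.2(c). If $1\le p<2^{4t}$, then $t\ge1$ and (2) gives $\rho_1\ge2^{6t}-1\ge2^{4t}$. This proves the first statement.

For a single step, (2) gives $1+\rho_0\le(1+p)(1+\rho_1)$. Every run starts with $\rho\ge2^{4t}$. Multiplying along the run proves the second statement. ∎

Put $M_h=M$, and $M_t=\min(M,s_{t+1})$ for $t<h$.

**Claim 4.7.** *A set $Q$ removed by a step at $v$ in phase $t$ fits $(G',\{v\},P,M_t,\omega(Q))$. Moreover, $1\le\omega(Q)\le M$, and the step leaves weight at least $\mu/8$ in $F'$.*

*Proof.* By Lemmas 3.4(b) and 3.7(b), $\bar R\langle y\rangle$ is a light piece at the start of the round. The round removes weight at most $\omega(\bar R)=\omega(R)$. This gives the bounds on weights.

All arcs leaving $Q$ have their tails in $Q\langle v\rangle$. By induction, every step of the round therefore has $Q\langle v\rangle\subseteq\bar R\langle y\rangle$. So (F3) follows from Lemma 4.3(b). Property (F2) holds because $Q$ is $\{v\}$-critical.

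It remains to check (F1). The bound $M$ is clear. Let $t<h$, and let $K$ be a block of $Q$ generated by $w$. Take a path from $y$ to $w$ in $\bar R\langle y\rangle$. It avoids $P$ by Lemma 4.3(b), so by (L3) it contains some $u'\in\Gamma_{t+1}$. We have $K\subseteq\bar R\langle u'\rangle$. Summing in a common optimal solution shows that $\omega(K)$ is at most the weight of $\bar R\langle u'\rangle$ at the start of the round. That weight is less than $s_{t+1}$, because $u'$ was no longer $(t+1)$-eligible. ∎

**The last parts.** If the process aborts, the last part of the decomposition is $F'$, with its residual profile.

Otherwise less than $\sum_tq_t\le\mu/8$ weight has been removed. No light piece remains, since its exit would be $0$-eligible. We now choose a *main part* $F^*$ and a set $X^*$ such that $F^*$ fits
$$(G',X^*,P\cup Z,M,\omega(F^*)).\tag{3}$$

*Case 1: there is no piece at an exit.* Then no block contains an exit. Take $F^*=F'$, and obtain $X^*$ from $X$ by adding the exits in $F'\langle X\rangle$. Criticality, (F1) and (F2) are preserved, and (F3) follows from (L1).

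*Case 2: there is a piece at an exit.* Choose one of minimum weight, say a piece at $y$, and let $F^*$ be a saturation of it. Let $X^*$ be the set of exits in $F^*\langle y\rangle$.

By Lemma 3.7(b) and minimality, every tight subset of $F^*$ that meets $X^*$ has weight $\omega(F^*)$. This gives criticality and (F2). Property (F1) is inherited from $F'$. Property (F3) follows from (L1) and from Lemma 4.3(b) applied to the piece $F^*\langle y\rangle$.

The remainder $F'\setminus F^*$ is one more part, with its residual profile. Its weight is less than $\mu/8$, since the chosen piece is not light.

In both cases the parts other than $F^*$ have total weight less than $\mu/4$. Each terminal or arc counted by $\pi_Z(F)$ contributes to the weight of the part that contains it or its tail. So (L2) gives
$$\pi_{P\cup Z}(F^*)\ge\pi_P(F^*)+\mu/4.\tag{4}$$

**The length of the description.** From now on, constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\alpha$, $\beta$ or $r$.

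Let $\tau$ be the last phase started. For step $i$, let $\omega_i$ be the weight it removes, and let $\hat\omega_i$ be the minimum of $\omega_i$ and the weight it leaves in $F'$. By Claim 4.7, $\hat\omega_i\ge\min(\omega_i,\mu/8)$. In particular, $\hat\omega_i=\omega_i$ unless the step aborts the process. Put
$$E=\mu(2/3)^\tau+\sum_i\hat\omega_i^{\,\gamma}\ \ge1.$$

Consider a decoder that is told the profile of the next part and is then handed that part. We claim that $O(E)$ bits suffice to tell it all the profiles. Integers are sent in a self-delimiting code.

1. The lists in use, and $Z$ if needed, take $O(\mu(2/3)^\tau)$ bits by (L4). This also covers $O(1)$ bits for each change of phase.
2. For step $i$ we send $\hat\omega_i$, whether it equals $\omega_i$, and what happens next. If the run continues, we send the index of the next head. This takes $O(\log(1+\hat\omega_i))=O(\hat\omega_i^{\,\gamma})$ bits.
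3. Starting another run in a round of phase $t$ takes $O(t)$ bits, as there are fewer than $2^{4t}$ heads. By Claim 4.6, the preceding run covers this cost.
4. The first vertices of the rounds of phase $t$ have increasing positions in $\Gamma_t$, and we send the gaps. Let $L_t=(3/2)^t\exp(64\cdot4^t)$. Since $\log e\le\log L_t+e/L_t$, a gap $e$ takes $O(4^t+e/L_t)$ bits. By (L1), the terms $e/L_t$ sum to at most $\mu(2/3)^t$ in phase $t$. A completed round has $\sum\hat\omega_i^{\,\gamma}\ge2^{4t\gamma}\ge4^t$, which covers its term $4^t$. For an aborted round we use $4^\tau\le\mu(2/3)^\tau$.
5. If there is a main part, then $\tau=0$. Its profile (3) is determined by the case, a subset of $\Gamma_0$, and the number $\omega(F')-\omega(F^*)<\mu/8$. This takes $O(\mu)$ bits.

**The saving.** Let $\Delta$ be $\Phi(j,M)$ minus the sum of $\Phi$ over the profiles of all parts, plus $\alpha\mu/4$ if there is a main part. We claim that $\Delta=\Omega(\alpha E)$.

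For $0\le a\le b$ we have $a^\gamma+b^\gamma-(a+b)^\gamma\ge(2-2^\gamma)a^\gamma$, since the left side is nondecreasing in $b$. Hence a step $i$ of phase $t$ contributes at least
$$\alpha(2-2^\gamma)\hat\omega_i^{\,\gamma}+\alpha\,\omega_i\bigl(g(M_t)-g(M)\bigr)\tag{5}$$
to $\Delta$. Both terms are nonnegative, and so is the contribution of the split in Case 2. Thus $\Delta=\Omega(\alpha\sum_i\hat\omega_i^{\,\gamma})$. If there is a main part, the term $\alpha\mu/4$ completes the claim.

Suppose instead that the process aborts. We show that (5) is $\Omega\bigl(\alpha\min(\omega_i,\mu/8)\,g(s_{\tau+1})\bigr)$ for each step of phase $\tau$.

- If $\tau=h$, use the first term and $\mu<s_{h+1}$.
- If $\tau<h$ and $g(M)\le g(s_{\tau+1})/2$, use the second term.
- Otherwise use the first term and $\hat\omega_i^{\,\gamma}\ge\hat\omega_i\,g(M)$, which holds as $\hat\omega_i\le M$.

The phase removes weight at least $q_\tau$, and $q_\tau\le\mu/8$. Therefore
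$$\Delta=\Omega\bigl(\alpha q_\tau g(s_{\tau+1})\bigr)=\Omega\bigl(\alpha\mu(0.9\cdot2^{-0.2})^\tau\bigr)=\Omega\bigl(\alpha\mu(2/3)^\tau\bigr),$$
and the claim follows. We now fix $\alpha$ so large that $\Delta$ exceeds the length of the description by at least $2$.

**Completing the induction.** Run the decoder on uniformly random bits. When it asks for a part with a profile of weight $i$ and block bound $M'$, give it each fitting set with probability equal to the mass of that set divided by $2^{\Phi(i,M')}$. If $i=j$, divide also by $\xi$. With the remaining probability, or on a malformed description, the decoder fails.

These probabilities sum to at most $1$. For $i<j$ this is the induction hypothesis. Weight $j$ occurs only for a main part that is all of $F$, and there it follows from the choice of $\xi$.

The decoder outputs the union of the parts. For a good $F$, the values $\pi_P$ of its parts sum to at least $\pi_P(F)$. Together with (4), this shows that the decoder outputs $F$ with probability at least
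$$4\cdot\frac{2^{\alpha\pi_P(F)}}{\xi\,2^{\Phi(j,M)}}.$$
The fraction is the probability of $F$ in our distribution. Summing over all good sets gives $1\ge4\cdot\frac12$, a contradiction. This proves Proposition 4.4. ∎

### 4.3 Building the lists: The proof of Lemma 4.5

Fix $x\in X\setminus P$ that reaches a terminal in $G-P$. Form $H$ from $G-P$ by adding a vertex $z$ and an arc from every terminal to $z$. All out-degrees in $H$ are at most $2$. Write $d(A)=|\delta_H(A)|$.

For a fitting set $F$, let $F_0=(F\setminus P)\langle x\rangle$ and $\Sigma=\delta_H(F_0)$. Each arc of $\Sigma$ belongs to $\delta_G(F)$ or joins a terminal of $F$ to $z$. A *region* is a subset of $F_0$ generated by $x$. Every region $A$ has $d(A)\ge1$.

**Claim 4.8.** *There are $\mu\ge1$, regions $A,A_1,\dots,A_h$ with $h=\lfloor(\log\mu)/10\rfloor$, and $\mu$ walks from $x$ in $H$ such that:*

*(i) $d(A)\le10\mu$ and $d(A_t)\le6\mu(2/3)^t$;*

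*(ii) the walks end with distinct arcs of $\Sigma$, and all their vertices except the last lie in $A$;*

*(iii) an arc whose head is outside $A_t$ lies on at most $2^t$ of the walks.*

*Proof.* Call a region *firm* if every region that properly contains it has larger $d$. We maintain a firm region $A$ and, for each arc of $\delta_H(A)$, one walk from $x$ that stays in $A$ until it ends with this arc. Initially, $A$ is maximal among the regions that minimize $d$. Then $d(A)\le2$, and Menger's theorem provides the walks.

Suppose that a walk ends with an arc $(u,v)\notin\Sigma$. We *split* it as follows. The set $A'=A\cup\{v\}$ is a region. Firmness and the degree bound give $d(A')=d(A)+1$. So $(u,v)$ is the only arc from $A$ to $v$, and two arcs from $v$ leave $A'$. Replace the walk by its two extensions along these arcs.

By firmness of $A$, no region containing $A'$ has smaller $d$ than $A'$. Passing to generated parts, the same holds for all sets between $A'$ and $F_0$. Menger's theorem thus gives $d(A')$ arc-disjoint paths from $A'$ to the complement of $F_0$, one starting with each arc of $\delta_H(A')$. Let the new $A$ be a maximal region that contains $A'$ and has the same value of $d$. It is firm, and each of the paths leaves it exactly once. Extend the walks along the paths up to these arcs.

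Every arc appended during a split has its tail among the vertices just added to $A$. It is appended to only one walk.

We proceed in *stages* $0,1,\dots$. In stage $\ell$ we go through the $n_\ell$ unfinished walks that exist at its start. If the current last arc of a walk is in $\Sigma$, we declare the walk finished. Otherwise we split it. We stop after the first stage $L$ in which at least $n_L/4$ walks finish. Such a stage exists because every split enlarges $A$. Select the walks that finish in stage $L$, and let $\mu$ be their number. They satisfy (ii).

For $\ell<L$ we have $n_{\ell+1}\ge\frac32n_\ell$. So at the start of any stage $\ell\le L$,
$$d(A)\le n_\ell+\tfrac14\sum_{i<\ell}n_i\le\tfrac32n_\ell.$$
Since $\mu\le n_L\le2^{L+1}$, we have $h\le L$. Let $A_t$ be the region at the start of stage $L-t$. Using $n_L\le4\mu$, we get $d(A_t)\le6\mu(2/3)^t$. The final region has $d(A)\le\frac52n_L\le10\mu$. This proves (i).

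An arc with head outside $A_t$ is either the last arc of one walk at the start of stage $L-t$, or is appended later, if at all. So it lies only on descendants of a single walk from that time. At most $2^t$ of these are selected, which proves (iii). ∎

Fix such a structure for every fitting $F$. Apply Lemma 2.1 in $H$ to $\{x\}$ and $\{z\}$. This gives listed sides $C\supseteq A$ and $C_t\supseteq A_t$ that obey the bounds in (i). Given $\mu$, the side $C$ is described by $O(\mu)$ bits and $C_t$ by $O(\mu(2/3)^t)$ bits.

**Construction of the lists.** Let $1\le t\le h$, and condition the distribution of $F$ on the values of $\mu$ and $C_t$. Put
$$p(v)=\Pr[v\in C\cup C_t],\qquad U(\theta)=\{v:p(v)\ge\theta\}\quad(0<\theta\le1).$$
An arc $(u,v)$ leaves $C\cup C_t$ with probability at least $p(u)-p(v)$. Hence
$$\int_0^1d(U(\theta))\,d\theta=\sum_{(u,v)}\max\{0,p(u)-p(v)\}\le\mathbb E[d(C\cup C_t)]\le16\mu.$$
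Let $\Lambda=64\cdot4^t$. The integral of $1/\theta$ over $[\exp(-\Lambda),1]$ is $\Lambda$. So some $\theta$ in this interval satisfies
$$\theta\cdot d(U(\theta))\le16\mu/\Lambda=\mu/4^{t+1}.\tag{6}$$

Set $U_t=U(\theta)$. This set depends only on $t$, $\mu$ and $C_t$. It contains $C_t$ and does not contain $z$. Let $\Gamma_t$ consist of the terminals in $U_t$ and the heads other than $z$ of the arcs in $\delta_H(U_t)$. Then $|\Gamma_t|\le d(U_t)\le\mu\exp(\Lambda)$.

Finally, put $Z=C\cap U_1\cap\dots\cap U_h$, and define $\Gamma_0$ as in (L1).

**Good sets.** Let $b_t$ be the number of arcs in $\delta_H(U_t)$ whose head is in $C$. The head of any arc in $\delta_H(U_t)$ lies in $C$ with conditional probability less than $\theta$. So (6) gives $\mathbb E[b_t\mid\mu]\le\mu/4^{t+1}$.

Call $F$ *good* if $\sum_{t=1}^h2^tb_t\le\mu/2$. Given $\mu$, this sum has expectation at most $\mu/4$. By Markov's inequality, $F$ is good with probability at least $1/2$. We verify the four properties for a good $F$.

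- (L1): An arc that leaves $Z$ either leaves $C$ or is counted by some $b_t$. So $|\Gamma_0|\le d(Z)\le11\mu$.
- (L2): Consider a selected walk whose last arc has its tail outside $Z$. Since $A\subseteq C$, the walk contains an arc counted by some $b_t$. The head of that arc is outside $U_t\supseteq A_t$. By (iii) there are at most $\sum_t2^tb_t\le\mu/2$ such walks. Each other selected walk contributes a distinct terminal or arc to $\pi_Z(F)$.
- (L3): For $t\ge1$ we have $\Gamma_0\subseteq U_t\cup\Gamma_t$. A path from $U_t$ to a terminal either ends in $U_t$ or leaves it, and in both cases it meets $\Gamma_t$.
- (L4): Send $\mu,C_h,\dots,C_1,C$ in this order. The lengths form a geometric series, and the $O(1+\log\mu)$ bits for $\mu$ are $O(\mu(2/3)^h)$.

This proves Lemma 4.5. ∎

## 5 Getting to $2^{O(k)}$: Proof of Theorems 1.1 and 1.2

### 5.1 A dynamic program over sets of terminals

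**Theorem 5.1.** *Given a network $G$ and $k\ge1$, one can find in $2^{O((r+1)(k+|W|))}|G|$ time at most $k$ arcs that meet all bad closed walks, if such arcs exist.*

*Proof.* For $B\subseteq W$, a *$B$-state* is a pair $(Q,T)$ such that $W\cap Q=B$ and $T$ is a solution for $Q$ of size at most $k$. Every bad closed walk visits $W$. So the desired arcs exist if and only if there is a $W$-state, and any $W$-state provides them.

A $B$-state $(Q',T')$ *dominates* a $B$-state $(Q,T)$ if some terminal-free set $U$ with $Q\setminus Q'\subseteq U\subseteq V(G)\setminus Q'$ satisfies
$$|T'|+|\delta_{G-Q'}(U)|\le|T|.$$
This can be tested with $k+1$ flow augmentations. Domination is transitive. Indeed, if $(Q'',T'')$ dominates $(Q',T')$ by means of $U'$, then it dominates $(Q,T)$ by means of $(U\cup U')\setminus Q''$.

**The algorithm.** We compute tables $\mathsf{DP}[B]$ in order of increasing $|B|$, starting with $\mathsf{DP}[\emptyset]=\{(\emptyset,\emptyset)\}$.

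For each $B_1\subsetneq B$ and each $(Q',T')\in\mathsf{DP}[B_1]$, apply Lemma 3.5 to $G-Q'$, $B\setminus B_1$ and $k$. For each listed pair $(Q'',T'')$, insert $(Q'\cup Q'',T'\cup T'')$ into $\mathsf{DP}[B]$ if it has at most $k$ arcs. It is a $B$-state by Claim 2.2. Afterwards, as long as an entry is dominated by another entry, delete it.

**Correctness.** We show by induction that every $B$-state $(Q,T)$ is dominated by an entry of $\mathsf{DP}[B]$. For $B=\emptyset$, take $U=Q$.

Otherwise choose a strong component of $G[Q]-T$ that contains a terminal and is not reachable from terminals in other components. Let $B_0$ be its set of terminals, and let $B_1=B\setminus B_0$. Let $Q_1$ be the set reachable from $B_1$ in $G-T$. The $B_1$-state $(Q_1,T_{Q_1})$ is dominated by some $(Q',T')\in\mathsf{DP}[B_1]$, by means of a set $U$. Put
$$S=\delta_{G-Q'}(U)\cup\bigl((T\setminus T_{Q_1})-Q'\bigr).$$
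Then $|T'|+|S|\le|T|$, and both $U$ and $(U\cup Q)\setminus Q'$ are $S$-closed in $G-Q'$.

Consider a walk in $G-Q'-S$ from $B_0$ to a terminal. It ends in $B_0$ and avoids $U$, so it also avoids $Q_1$. It is therefore a walk inside the chosen component, which has at most $r$ red arcs. Lemma 3.5 thus lists a pair $(Q'',T'')$ with $|T''|+|S-Q''|\le|S|$. The inserted state dominates $(Q,T)$ by means of $(U\cup Q)\setminus(Q'\cup Q'')$. By transitivity, some surviving entry dominates $(Q,T)$ as well.

**Run time analysis.** Given a $B$-state $(Q,T)$, take a saturation $\bar Q$ and a $B$-critical tight subset $F$ of $\bar Q$. By Lemma 3.2(a), $F$ together with an optimal solution dominates $(Q,T)$ by means of $\bar Q\setminus F$.

Assign such a set $F$ to every entry of $\mathsf{DP}[B]$. If two entries receive the same $F$, then an entry that dominates the state of $F$ dominates both of them. No entry dominates another, so the assignment is injective.

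By Theorem 4.1, every table therefore has $2^{O((r+1)(k+|W|))}$ entries. The numbers of inserted states and of domination tests obey a bound of the same form. ∎

### 5.2 Combining all parts

*Proof of Theorem 1.2.* First suppose that we know a feasible vertex set $\hat W$ of size at most $k+1$. Replace each vertex $v$ by an arc $(v^-,v^+)$, which is red if $v$ is marked. Join $v^+$ to the vertices $u^-$, for all out-neighbours $u$ of $v$, by a binary out-tree with new internal vertices. With terminals $\{v^-:v\in\hat W\}$, this is a network of size $O(n+m)$.

A closed walk that uses an arc of the tree of $v$ also uses $(v^-,v^+)$. So it suffices to delete arcs of the latter kind, and this corresponds to deleting vertices. By trying each budget up to $k$, Theorem 5.1 finds a smallest feasible set of size at most $k$, if there is one, in $2^{O((r+1)k)}(n+m)$ time.

To obtain $\hat W$, insert the vertices of the input one at a time. The previous solution together with the new vertex is feasible. If some induced subgraph has no solution, then neither has the input. ∎

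*Proof of Theorem 1.1.* Theorem 1.2 with $r=0$ gives the running time $2^{O(k)}n(n+m)$. To remove the factor $n$, we use the following case of the main theorem of [14].

Consider a hereditary, linear-time recognizable class of marked digraphs. Assume that it contains all arcless digraphs, and that it contains a digraph exactly when it contains all its strong components. Assume also the following.

1. Given any deletion set $\hat W$ into the class, one can find a smallest deletion set of size at most $k$, or rule it out, in $O(c^k|\hat W|(n+m))$ time, for a constant $c\ge2$.
2. Given a digraph outside the class, one can find in linear time vertices $u,v$ such that every deletion set avoiding them meets all $u$–$v$ paths.

Then the deletion problem can be solved in $O(c^kk(n+m))$ time.

We apply this to the class of digraphs with no cycle through a marked vertex, after subdividing loops. For condition 1, run the procedure from the preceding proof, inserting only the vertices of $\hat W$. For condition 2, take a marked vertex $v$ on a cycle and its successor $u$ on that cycle. ∎

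## 6 Conclusion and Further Research

We have shown that Subset-DFVS can be solved in time single-exponential in $k$ and linear in the input size. The algorithm needs only important cuts, maximum flows and a table indexed by sets of terminals. Most of the work lies in proving that this table stays small.

The base of the exponent that follows from our proof is very large, and we did not try to optimize it. A better bound in Theorem 4.1 would improve the running time without any change to the algorithm. The algorithm also uses exponential space, and we do not know whether polynomial space suffices.

Our argument uses that a closed walk cannot return from a set with no outgoing arcs. It therefore does not cover Directed Multiway Cut, where paths into such a set are also forbidden. The best published bound for that problem is $k^{O(k)}n^{O(1)}$ [4], and it would be interesting to make it single-exponential.
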